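\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\subseteq}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Em}{\mathbb{E}_{\mathrm{mid}}}
\newcommand{\Eo}{\mathbb{E}_{\mathrm{out}}}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{The cost of Behrend's sphere:\\ A nearly polynomial bound for Moser's cube problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We show that a subset of $\{-1,0,1\}^n$ with no three-term arithmetic progression has density at most $n^{-c/\log\log n}$, where $c>0$ is an absolute constant. Behrend's sphere has density of order $n^{-1/2}$, so this determines the logarithm of the extremal density in Moser's cube problem up to a factor $O(\log\log n)$. The best bound in the literature saves a power of $\log\log\log\log n$. Our estimate extends to the powers of every finite set that contains a progression. Hence the slicing step in the constructions of Salem--Spencer, Behrend and Elsholtz--Hunter--Proske--Sauermann cannot be replaced by anything that loses less than a nearly polynomial factor.
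\end{abstract}

\section{Introduction}

Call a subset of an abelian group \emph{progression-free} if it has no three distinct elements with $x+z=2y$, and write $r_3(X)$ for the size of a largest progression-free subset of $X$. The classical large progression-free sets, due to Salem and Spencer \cite{SS} and to Behrend \cite{Be}, are built in two steps. One first chooses a set $T$ of digits that behaves like a convex set. One then passes from the product $T^n$, which is full of progressions, to a level set of a strictly convex function. Elsholtz, Hunter, Proske and Sauermann \cite{EHPS} improved the first step by using two-dimensional digits, and so lowered the constant in Behrend's bound. Elsholtz and Roth \cite{ER} recently went further in this direction.

This paper is about the second step. For fixed $T$, it loses a factor polynomial in $n$. How much of this loss is necessary? The basic case is $T=\{-1,0,1\}\su\Z$. Here a progression in $T^n$ is a geometric line of the cube, and the problem of estimating $r_3(\{-1,0,1\}^n)$ was posed by Moser \cite{Mo} in 1970. The largest sphere centred at the origin gives
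\begin{equation}\label{eq-sphere}
r_3(\{-1,0,1\}^n)\ge \Omega(3^n\cdot n^{-1/2}),
\end{equation}
see Koml\'os \cite{Ko} and Chv\'atal \cite{Ch}, and see \cite{Po1} for a better constant.

Upper bounds have been far from (\ref{eq-sphere}). The density Hales--Jewett theorem of Furstenberg and Katznelson \cite{FK} gives $o(3^n)$, and its proof by Polymath \cite{Po2} gives $O(3^n/\sqrt{\log^* n})$. The strongest bound that we know of in the literature is
\[r_3(\{-1,0,1\}^n)\le O\big(3^n\cdot(\log\log\log\log n)^{-c}\big),\]
which follows from the work of Bhangale, Khot, Liu and Minzer \cite{BKLM2} on combinatorial lines. The methods behind the strong forms of Roth's theorem do not apply directly. The Ellenberg--Gijswijt theorem \cite{EG} finds progressions that may wrap around. The arguments of Kelley and Meka \cite{KM}, refined in \cite{BS,Ra}, need an ambient set that is approximately closed under addition.

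Our main result comes close to the shape of (\ref{eq-sphere}).

\begin{theorem}\label{thm-moser}
There is an absolute constant $c>0$ such that, for all sufficiently large $n$,
\[r_3(\{-1,0,1\}^n)\le 3^n\cdot n^{-c/\log\log n}.\]
\end{theorem}

Thus the extremal density is $\exp(-(\log n)^{1+o(1)})$. The bound carries over to every set of digits for which the question is not trivial.

\begin{theorem}\label{thm-digits}
There is an absolute constant $c>0$ with the following property. Let $T$ be a finite subset of an abelian group, and suppose that $T$ is not progression-free. If $n$ is large in terms of $|T|$, then $r_3(T^n)\le |T|^n\cdot n^{-c/\log\log n}$.
\end{theorem}

This covers the grids $\{1,\dots,M\}^n$ for fixed $M\ge3$. It also covers the classical digit set $\{0,\dots,(p-1)/2\}\su\mathbb F_p$ for $p\ge5$, and the building blocks of \cite{EHPS,ER} discretised modulo a large prime. A further consequence is a nearly polynomial bound in the geometric Hales--Jewett theorem for three letters.

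\begin{theorem}\label{thm-colour}
There is an absolute constant $C$ such that, for large $r$ and $n\ge r^{C\log\log r}$, every $r$-colouring of $\{-1,0,1\}^n$ has a monochromatic geometric line.
\end{theorem}

Colouring each point by its number of zeros shows that $n\ge r$ is necessary here.

Let us be clear about what is not proved. We do not remove the factor $\log\log n$, although we expect the truth in Theorem \ref{thm-moser} to be polynomial. Our results concern a fixed set of digits in high dimension, and they give no new bound for $r_3(\{1,\dots,N\})$.

The proof is a density increment argument over random walks, in which a constant gain costs only a polylogarithmic factor in the length of the walk. Several ingredients have earlier sources. Using many frequencies in a single increment goes back to Heath-Brown \cite{HB} and Szemer\'edi \cite{Sz}. Our bounded models are instances of the transference principle of Green and Tao \cite{GT}, in the duality form of \cite{Go,RTTV}. Applying an inverse theorem to a dual function is the device called stashing in \cite{Ma}. The closest relative of Lemma \ref{lem-inverse} is the inverse theorem for the swap norm of Bhangale, Khot, Liu and Minzer \cite{BKLM1}; compare also the product test of Harrow and Montanaro \cite{HM}. We need polynomial bounds, and we obtain them for symmetric functions with the help of a quantum de Finetti theorem \cite{CKMR}.

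Section \ref{sec-overview} describes the argument and reduces it to two propositions. Section \ref{sec-deduction} derives the three theorems. The two propositions are proved in Sections \ref{sec-count} and \ref{sec-models}.

\medskip
\noindent\textit{Notation.} Throughout, $n$ is large, $L=\log n$, and $e(x)=\exp(2\pi ix)$. Constants implied by $O(\cdot)$ are absolute. A number is \emph{dyadic} if it equals $2^{-j}$ for an integer $j\ge2$. A complex-valued function is \emph{$1$-bounded} if its modulus is at most $1$.

\section{Proof Overview}\label{sec-overview}

We sample a progression-free set $A\su\Z^n$ at the endpoint of a symmetric random walk of random length. If a walk is continued once by some further steps and once by their negatives, then the three endpoints form a progression. We show that such progressions occur in $A$ unless $A$ is denser along some shorter walk. The steps of the shorter walk are sums of blocks of old steps.

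A \emph{configuration} is a finite multiset of non-zero vectors of $\Z^n$, called \emph{steps}. We write $\omega+\omega'$ for the union with multiplicities, $\omega-\omega'$ for the union of $\omega$ with the negatives of the steps of $\omega'$, and $\omega\setminus\omega'$ for removal. The sum of the steps of $\omega$ is $\Sigma\omega\in\Z^n$. The \emph{shape} $|\omega|$ records the steps up to sign. A \emph{$\rho$-thinning} of $\omega$ keeps each step independently with probability $\rho$.

For a finitely supported measure $\mu$, let $\Poi(\mu)$ be the law of the random multiset in which the multiplicities are independent Poisson variables with means $\mu(v)$. We use two standard properties freely. Independent Poisson configurations add, and conversely, labelling the steps independently splits a Poisson configuration into independent ones. If $\mu$ is symmetric, then the signs of the steps are independent and uniform given the shape.

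A \emph{step law} is a finitely supported symmetric probability measure $\nu$ on $\Z^n\setminus\{0\}$. Let $\kappa(\nu)$ be the probability that two independent samples from $\nu$ have a common non-zero coordinate. A \emph{walk} is a triple $W=(z,\nu,\tau)$ with $z\in\Z^n$, a step law $\nu$, and a real number $\tau\ge1$ such that $\kappa(\nu)\tau^2\le1$. Considering first non-zero coordinates shows that $\kappa(\nu)\ge1/n$, so $\tau\le\sqrt n$.

Fix an integer $q\ge3$ and a number $\eps>0$, both to be chosen at the end of this section, and put $\gamma=\eps/\log L$. Let $f_z(\omega)=1_A(z+\Sigma\omega)$, and let $\bar f_z(\omega)$ be the average of $f_z$ over all choices of signs for the steps of $\omega$. We measure the density of $A$ along $W$ by
\[\Psi(W)=\E\,\bar f_z(\omega)^q,\qquad\text{where $s$ is uniform in $[\tau,2\tau)$ and }\omega\sim\Poi(s\nu).\]

\begin{proposition}\label{prop-main}
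For suitable constants $q$ and $\eps$ and all large $n$, the following holds. If $A\su\Z^n$ is progression-free, then every walk $W=(z,\nu,\tau)$ satisfies $\Psi(W)\tau^\gamma\le n^{\gamma/8}$.
\end{proposition}

Suppose that this fails. \emph{In the rest of this section, and in Sections \ref{sec-count} and \ref{sec-models},} we fix a walk $W=(z,\nu,\tau)$ for which $\Psi(W)\tau^\gamma$ exceeds $n^{\gamma/8}$ and is within a factor $1+1/L$ of the supremum over all walks. Write $\Psi=\Psi(W)$. Then $\tau\ge n^{1/8}$ and $\Psi\ge n^{-\gamma}$, and every walk $W'=(z',\nu',\tau')$ satisfies
\begin{equation}\label{eq-extremal}
\Psi(W')\le(1+1/L)(\tau/\tau')^\gamma\,\Psi.
\end{equation}
We say that a configuration has \emph{intensity} $s$ if its law is $\Poi(s\nu)$. Dropping the subscript $z$, put
\[w=\bar f^{\,q}/\Psi,\qquad h=f/\bar f,\qquad g=wh,\]
with $h=0$ where $\bar f=0$. The weight $w$ depends only on the shape, and $g$ averages to $w$ over the signs. Moreover, $wh^j\le n^\gamma$ for $0\le j\le q$.

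For a fixed configuration $\xi$, the value $\bar f(\xi+\zeta)$ is an average of values $\bar f_{z'}(\zeta)$, one for each choice of signs in $\xi$. By Jensen's inequality and (\ref{eq-extremal}),
\begin{equation}\label{eq-w}
\E\,w(\xi+\zeta)\le1+o(1)\quad\text{if the intensity of $\zeta$ is uniform in }[\tau/4,\tau/2).
\end{equation}
Let $\Em$ and $\Eo$ denote expectation over pairs $(s,\omega)$, where $\omega$ has intensity $s$, and $s$ is uniform in $[\tau,5\tau/4)$ or in $[7\tau/4,2\tau)$, respectively. Functions of $(s,\omega)$ on these two spaces are called \emph{middle} and \emph{outer} functions. For outer functions we write $\|F\|_{p,w}=(\Eo\,w|F|^p)^{1/p}$. By (\ref{eq-w}), the mean of $w$ is at most $1+o(1)$ on each quarter of $[\tau,2\tau)$. Its overall mean is $1$, so
\begin{equation}\label{eq-means}
\Em\,g=1+o(1),\qquad \Eo\,wh=\Eo\,w=1+o(1).
\end{equation}

To count progressions, choose $s\in[\tau,5\tau/4)$ and $t\in[7\tau/4,2\tau)$ uniformly and independently. Given these, let $m$ and $y$ be independent configurations of intensities $s$ and $t-s$. For outer functions $F,F'$ and a middle function $G$, define
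\[\Lambda(F,F',G)=\E\,w(m+y)\,F(t,m+y)\,F'(t,m-y)\,G(s,m).\]
As $m+y$ and $m-y$ have the same shape, $\Lambda$ is symmetric in $F$ and $F'$, and
\begin{equation}\label{eq-holder}
|\Lambda(F,F',G)|\le\|F\|_{2,w}\|F'\|_{2,w}\|G\|_\infty.
\end{equation}
We may write $y=y_1+y_2$, with intensities $3\tau/2-s>\tau/4$ and $t-3\tau/2$. Then (\ref{eq-w}) gives
\begin{equation}\label{eq-condw}
\E[w(m+y)\mid s,m,y_1]\le2.
\end{equation}

Next we introduce the seminorms that control $\Lambda$. A \emph{phase} is a function $\theta\colon\Z^n\to\mathbb R$, extended to configurations by $\theta(\omega)=\sum_{v\in\omega}\theta(v)$. It is \emph{odd} if $\theta(-v)=-\theta(v)$. For dyadic $\eta$, the \emph{$\eta$-splitting} of $(s,\omega)$ is defined as follows. Put
\[s^\circ=\big(\lfloor s/(\eta\tau)\rfloor-1\big)\eta\tau,\]
let $\xi$ be an $(s^\circ/s)$-thinning of $\omega$, and let $\zeta=\omega\setminus\xi$. Then $s-s^\circ$ is uniform in $[\eta\tau,2\eta\tau)$, the configuration $\zeta$ has intensity $s-s^\circ$, and $(s-s^\circ,\zeta)$ is independent of $(s^\circ,\xi)$. For a middle function $G$ and an outer function $F$, let
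\begin{align*}
\|G\|_\eta&=\E_{s^\circ,\xi}\ \max_{\theta\text{ odd}}\ \big|\E_{s,\zeta}\,G(s,\xi+\zeta)e(\theta(\zeta))\big|,\\
\|F\|^*_\eta&=\E_{s^\circ,\xi}\ \max_{\theta\text{ odd}}\ \E_{s,|\zeta|}\,w(\xi+\zeta)\big|\E_{\pm}F(s,\xi+\zeta)e(\theta(\zeta))\big|,
\end{align*}
where $\E_\pm$ averages over the signs in $\zeta$. By the triangle inequality, neither seminorm decreases when $\eta$ is halved.

It helps to have a dual description. An \emph{$\eta$-atom} is a function
\[a(s,\omega)=\E[c\cdot e(\theta(\zeta))\mid s,\omega],\]
where $\theta$ is an odd phase and $|c|\le1$. For a \emph{middle} atom, $\theta$ and $c$ are determined by $s^\circ$, $\xi$ and independent auxiliary randomness. For an \emph{outer} atom, $c$ may in addition depend on $s$ and $|\zeta|$. The atoms of each kind form a convex set that contains $\pm1$ and is closed under conjugation. We have $\|G\|_\eta=\max_a\re\Em\,Ga$ and $\|F\|_\eta^*=\max_a\re\Eo\,wFa$.

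The proof rests on the following two statements. The first says that the seminorms control $\Lambda$ with polynomial bounds.

\begin{proposition}\label{prop-count}
There is an absolute constant $K\in\mathbb N$ such that the following holds. Let $F,F',G$ be $1$-bounded, let $0<\delta\le1/L$, and suppose that $|\Lambda(F,F',G)|\ge\delta$. Then $\|F\|^*_\eta$, $\|F'\|^*_\eta$ and $\|G\|_\eta$ are all at least $\delta^K$, for every dyadic $\eta\le\delta^K$.
\end{proposition}

The second uses the extremality of $W$. It provides models for $h$ and $g$ whose size grows very slowly with the required accuracy.

\begin{proposition}\label{prop-model}
There is an absolute constant $K'$ such that the following holds. Let $\eta\in[n^{-q\gamma},1/L]$ be dyadic, and put $H=e^{3/L}\eta^{-K'\gamma}$. Then there are a real outer function $F$ and a middle function $G$ with
\[\|F\|_{q,w}\le H,\qquad 0\le G\le H,\qquad \|h-F\|^*_\eta\le\eta,\qquad\|g-G\|_\eta\le\eta.\]
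\end{proposition}

Both statements need an accuracy of at most $1/L$. This is the source of the factor $\log\log n$ in our theorems. We now combine them.

\begin{proof}[Proof of Proposition \ref{prop-main} assuming Propositions \ref{prop-count} and \ref{prop-model}]
Take $q=36K$. Let $\eta_0$ be the largest dyadic number not exceeding $L^{-2K}$, let $\eta_{i+1}=\eta_i^2$, and let $k$ be the first index with $\eta_k<n^{-q\gamma}$. For large $n$ we have $k\ge1$. For $i<k$, let $\tilde F_i,G_i$ be given by Proposition \ref{prop-model} with $\eta=\eta_i$. Put $\tilde F_k=h$ and $G_k=g$. In all cases, $\|\tilde F_i\|_{q,w}$ and $\|G_i\|_\infty$ are at most $\eta_i^{-1/q}$.

Let $F_i$ agree with $\tilde F_i$ where $|\tilde F_i|\le\eta_i^{-3/q}$, and vanish elsewhere. Then
\[\|\tilde F_i-F_i\|_{1,w}\le\eta_i^{-1}\eta_i^{3(q-1)/q}\le\eta_i,\]
so $\|h-F_i\|^*_{\eta_i}\le2\eta_i$. Hence $\|F_{i+1}-F_i\|^*_{\eta_i}\le4\eta_i$ and $\|G_{i+1}-G_i\|_{\eta_i}\le2\eta_i$.

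Put $\Lambda_i=\Lambda(F_i,F_i,G_i)$. The difference $\Lambda_{i+1}-\Lambda_i$ is a sum of three values of $\Lambda$. In each of them, one argument is $F_{i+1}-F_i$ or $G_{i+1}-G_i$, and all arguments are bounded by $2\eta_i^{-6/q}$. After rescaling, Proposition \ref{prop-count} with $\delta=(5\eta_i)^{1/K}$ gives
\[|\Lambda_{i+1}-\Lambda_i|=O\big(\eta_i^{1/K-18/q}\big)=O\big(\eta_i^{1/(2K)}\big).\]
Therefore $\Lambda_k=\Lambda_0+o(1)$.

For $\eta=\eta_0$ we have $H=e^{2KK'\eps}+o(1)=1+O(\eps)$. Since constants are atoms, (\ref{eq-means}) shows that $\Em G_0$ and $\Eo wF_0$ are both $1+o(1)$. Together with $G_0\le H$ and $\|F_0\|_{2,w}\le H+o(1)$, this gives $\Em|G_0-1|=O(\eps)$ and $\|F_0-1\|_{2,w}=O(\sqrt\eps)$. By (\ref{eq-holder}) and (\ref{eq-condw}),
\[\Lambda_0=\Lambda(1,1,G_0)+O(\sqrt\eps)=1+O(\sqrt\eps).\]
We choose $\eps$ so small that $\Lambda_0\ge1/2$.

On the other hand, the integrand of $\Lambda_k$ is at most $n^{2\gamma}$. It vanishes unless $z+\Sigma m$ and $z+\Sigma m\pm\Sigma y$ all lie in $A$, which forces $\Sigma y=0$. In that case, either $y$ is empty, or its first step shares a non-zero coordinate with another step. Thus
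\[\Lambda_k\le n^{2\gamma}\big(e^{-\tau/2}+\tau\kappa(\nu)\big)=o(1),\]
a contradiction.
\end{proof}

\section{Deduction of main results}\label{sec-deduction}

To apply Proposition \ref{prop-main}, we need one long walk that sees the density of $A$ in the cube.

\begin{proof}[Proof of Theorem \ref{thm-moser}]
Let $A\su\{-1,0,1\}^n$ be progression-free of density $\alpha\ge1/n$. Call a point of the cube \emph{balanced} if its number of zeros is within $2n^{0.6}$ of $n/3$. For balanced $z$, let $\nu_z$ be uniform on the unit vectors $\pm e_i$ with $z_i=0$. Then $\kappa(\nu_z)\le4/n$, so $W_z=(z,\nu_z,n^{1/4})$ is a walk. With probability $1-o(1)$, its configuration $\omega$ has at most $n^{0.3}$ steps.

Choose $z$ uniformly from the cube, and condition on the number of steps being $k\le n^{0.3}$. Let $x$ be a point with $N$ zeros, where $|N-n/3|\le n^{0.6}$. Every ordered list of $k$ distinct non-zero coordinates of $x$ describes a way to reach $x$ from a balanced point. So the probability that $z$ is balanced and $z+\Sigma\omega=x$ is at least
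\[3^{-n}\cdot\frac{(n-N)(n-N-1)\cdots(n-N-k+1)}{(2(N+k))^k}=3^{-n}\big(1+O(n^{-0.4})\big)^k=(1+o(1))3^{-n}.\]
The points $x$ that we excluded have density $o(1/n)$. Hence $\E f_z(\omega)\ge\alpha/2$ for some balanced $z$, and then $\Psi(W_z)\ge(\alpha/2)^q$ by Jensen's inequality. Proposition \ref{prop-main} now gives $(\alpha/2)^q\le n^{-\gamma/8}$. This proves the theorem with $c=\eps/(9q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-digits}]
Let $P=\{a-d,a,a+d\}\su T$ consist of three distinct elements. Partition $T^n$ according to the positions and the values of the entries outside $P$. Each part is a copy of $P^k$ for some $k$. The parts with $k<n/|T|$ cover a proportion of $T^n$ that is exponentially small in $n$. The bijection $\{-1,0,1\}^k\to P^k$ given by $x_i\mapsto a+x_id$ sends progressions to progressions. So Theorem \ref{thm-moser} applies in each of the remaining parts, and the claim follows after halving $c$.
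\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-colour}]
For large $C$ we have $n^{-c/\log\log n}<1/r$. Apply Theorem \ref{thm-moser} to the largest colour class.
\end{proof}

\section{Counting progressions along the walk}\label{sec-count}

In this section we prove Proposition \ref{prop-count}. We start with two elementary estimates.

\begin{fact}\label{fact-thin}
Let $S$ be a $\rho$-thinning of a finite set.
\begin{itemize}
\item[(i)] If $x_i\in[0,1]$ for all $i$, then $\E\big[\prod_{i\notin S}x_i\cdot(1-\prod_{i\in S}x_i)\big]\le\rho$.
\item[(ii)] If $S'$ is a $\lambda$-thinning of $S$ and $\varphi$ is $1$-bounded, then $\E\big|\E[\varphi(S)\mid S']-\E\varphi(S)\big|^2\le\lambda$.
\end{itemize}
\end{fact}

\begin{proof}
The expectation in (i) is $u(\rho)-u(0)$, where $u(\rho)=\prod_i(x_i+\rho(1-x_i))$. The function $u$ is convex on $[0,1]$, with $u(0)\ge0$ and $u(1)=1$. This gives (i).

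For (ii), the pairs $(1_{i\in S},1_{i\in S'})$ are independent. Each has squared correlation $\lambda(1-\rho)/(1-\lambda\rho)\le\lambda$. Now expand $\varphi$ in the orthonormal basis of products of standardised indicators.
\end{proof}

Part (ii) shows that an atom is close to an average of phases on any small random part of its argument.

\begin{lemma}\label{lem-local}
Let $a$ be an $\eta$-atom, fix $(s,\omega)$, and let $\sigma\le\eta\tau$. Let $\zeta_1$ be a $(\sigma/s)$-thinning of $\omega$, and let $\xi_1=\omega\setminus\zeta_1$. Define
\[\hat a=\E\big[c\,e(\theta(\xi_1\setminus\xi))\cdot e(\theta(\zeta_1))\ \big|\ \xi_1,\zeta_1\big],\]
where $\xi$ is an $(s^\circ/(s-\sigma))$-thinning of $\xi_1$, and $c,\theta$ are the data of the atom for the splitting $\omega=\xi+(\omega\setminus\xi)$. Then $\E|a(s,\omega)-\hat a|^2\le\sigma/(\eta\tau)$.
\end{lemma}

\begin{proof}
Here $\zeta=\omega\setminus\xi$ is a $(1-s^\circ/s)$-thinning of $\omega$, and $\zeta_1$ is a $(\sigma/(s-s^\circ))$-thinning of $\zeta$. Apply Fact \ref{fact-thin}(ii).
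\end{proof}

The main tool of this section is the following inverse theorem. Its phase need not be odd.

\begin{lemma}\label{lem-inverse}
There is an absolute constant $C$ such that the following holds. Let $\sigma\ge1$ and $0<\delta\le1/2$, and put $\Theta=\log(2+\sigma)/\delta$. Let $G$ be a $1$-bounded function on configurations, and suppose that
\begin{equation}\label{eq-box}
\E\,G(\omega_1+\omega_3)\overline{G(\omega_2+\omega_3)}\,\overline{G(\omega_1+\omega_4)}G(\omega_2+\omega_4)\ge\delta
\end{equation}
for independent $\omega_1,\dots,\omega_4$ of intensity $\sigma$. Then for every $\ell\le\Theta^{-C}\sigma$ there is a phase $\theta$ with
\[\E_\xi\big|\E_\zeta\,G(\xi+\zeta)e(\theta(\zeta))\big|\ge\delta^2/100,\]
where $\xi$ and $\zeta$ are independent of intensities $2\sigma-\ell$ and $\ell$.
\end{lemma}

For a symmetric tensor $X\in\mathcal H^{\otimes k}$, let $\rho_j(X)$ be the partial trace of the rank-one operator $XX^*$ onto $j$ factors. We write $\Sym$ for the orthogonal projection onto symmetric tensors. We use the following result of Christandl, K\"onig, Mitchison and Renner \cite[Section II]{CKMR}.

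\begin{theorem}\label{thm-definetti}
Let $\rho$ be a positive operator of trace one supported on the symmetric subspace of $(\mathbb C^d)^{\otimes k}$. Then its partial trace onto $j$ factors is within $O(dj/k)$, in trace norm, of a convex combination of operators $(\chi\chi^*)^{\otimes j}$ with unit vectors $\chi\in\mathbb C^d$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem-inverse}]
Let $k$ be very large in terms of all other parameters, and let $\mathcal H=L^2(\Poi(\sigma\nu/k))$. Regard $G$ as a symmetric function of $2k$ independent configurations of intensity $\sigma/k$. It is then an element of $\mathcal H^{\otimes k}\otimes\mathcal H^{\otimes k}$ of norm at most $1$. The left side of (\ref{eq-box}) is the sum of the fourth powers of its singular values. So the top term $\lambda X\otimes Y$ of its singular value decomposition has $\lambda^2\ge\delta$. The unit vectors $X,Y$ are symmetric and pointwise bounded by $1/\lambda$. Since $G$ is symmetric,
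\[\|\Sym(X\otimes Y)\|\ge\lambda\ge\sqrt\delta.\]
We first reduce to a subspace of small dimension, and then apply Theorem \ref{thm-definetti}.

For a subspace $V\su\mathcal H$, let $Q$ be the projection onto $V^\perp$, and let $N=Q_1+\dots+Q_k$, where $Q_i$ acts on the $i$-th factor. Consider
\[\Phi(V)=\langle X,\log(1+N)X\rangle+\langle Y,\log(1+N)Y\rangle.\]
Start with $V$ spanned by the indicator of the empty configuration. Then $N$ counts the non-empty arguments, so $\langle X,NX\rangle$ and $\langle Y,NY\rangle$ are at most $\sigma/\delta$. These bounds persist when $V$ grows, and they give $\Phi(V)=O(\Theta)$. Let $\beta=\Theta^{-C_0}$, with $C_0$ a large constant. As long as adding one vector to $V$ lowers $\Phi$ by at least $\beta$, we add it. The process stops with $\dim V\le\Theta^{O(1)}$.

For $d\ge0$, let $X_d$ be the component of $X$ on which $2^d\le N<2^{d+1}$. Let $X_{-1}$ be the component on which $N=0$, and define $Y_d$ likewise. Adding a unit vector $u\perp V$ replaces $N$ by $N-N_u$, where $N_u=\sum_i(uu^*)_i$ commutes with $N$. This lowers $\log(1+N)$ by at least $N_u/(1+N)$. Since the process has stopped, $\langle Y_d,N_uY_d\rangle\le2^{d+1}\beta$ for every such $u$. In other words,
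\begin{equation}\label{eq-spread}
\|Q\rho_1(Y_d)Q\|_{\mathrm{op}}\le2^{d+1}\beta/k,
\end{equation}
and the same holds for $X_d$.

We claim that, whenever $\max(d,d')\ge0$,
\begin{equation}\label{eq-pieces}
\|\Sym(X_d\otimes Y_{d'})\|^2\le2^{-\max(d,d')}+2\beta.
\end{equation}
We may assume $d\ge d'$. Put $Z=N^{-1}X_d$, so that $\|Q_1Z\|^2=\langle Z,NZ\rangle/k\le2^{-d}/k$. By symmetry,
\[\Sym(X_d\otimes Y_{d'})=k\Sym(Q_1Z\otimes Y_{d'}).\]
To bound the norm of $\Sym(Q_1Z\otimes Y_{d'})$ from above, we symmetrise only the first factor of $Z$ together with the $k$ factors of $Y_{d'}$. The result has squared norm
\[\frac{\|Q_1Z\|^2\|Y_{d'}\|^2+k\tr\big(Q\rho_1(Z)Q\,\rho_1(Y_{d'})\big)}{k+1}\le\frac{2^{-d}+2^{-d}2^{d'+1}\beta}{k^2},\]
by (\ref{eq-spread}). This proves (\ref{eq-pieces}).

The components of $X$ and $Y$ with $N\ge100\sigma/\delta^2$ have norm at most $\sqrt\delta/10$. Only $O(\Theta)$ values of $d$ lie below this threshold. Let $Y'$ be the sum of the $Y_d$ with $2^d\le1/\beta$. For large $C_0$, the triangle inequality and (\ref{eq-pieces}) give $\|\Sym(X\otimes Y')\|^2\ge\delta/4$. Symmetrising only $j$ factors of each tensor, we obtain
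\begin{equation}\label{eq-trace}
\tr\big(\Sym\cdot(\rho_j(X)\otimes\rho_j(Y'))\big)\ge\delta/4\qquad(1\le j\le k).
\end{equation}

On $Y'$ we have $N\le2/\beta$. So compressing $\rho_j(Y')$ to $V^{\otimes j}$ removes trace at most $2j/(\beta k)$. By Cauchy--Schwarz, it changes the operator by $O(\sqrt{j/(\beta k)})$ in trace norm. Decompose $Y'=\sum_SY'_S$ according to the set $S$ of factors that lie in $V^\perp$. The compressed operator is the sum of the partial traces of $Y'_S(Y'_S)^*$ over the sets $S$ avoiding the first $j$ factors. Each $Y'_S$ is symmetric in its at least $k-2/\beta$ factors from $V$, so Theorem \ref{thm-definetti} applies to each term. For $j=\lfloor\Theta^{-C_1}k\rfloor$ with $C_1$ large, the total error is below $\delta/8$. Thus (\ref{eq-trace}) yields a unit vector $\chi$ with
\[\tr\big(\Sym\cdot(\rho_j(X)\otimes(\chi\chi^*)^{\otimes j})\big)\ge\delta/8.\]

Write $\Sym$ as the average over all permutations of the $2j$ factors. A permutation that moves exactly $i$ factors from the first group to the second contributes $b_i=\langle\chi^{\otimes i},\rho_i(X)\chi^{\otimes i}\rangle$. The numbers $b_i$ are non-increasing and lie in $[0,1]$. With $j'=\lfloor j/4\rfloor$, only a proportion $O(1/j)$ of the permutations has $i<j'$. Hence $b_{j'}\ge\delta/16$. Since $\rho_k(G)\ge\lambda^2XX^*$ as operators, it follows that
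\begin{equation}\label{eq-chi}
\E_{x_{i+1},\dots,x_{2k}}\Big|\E_{x_1,\dots,x_i}G(x_1+\dots+x_{2k})\,\overline{\chi(x_1)\cdots\chi(x_i)}\Big|^2\ge\delta^2/16\qquad(i\le j').
\end{equation}

It remains to turn $\chi$ into a phase. As $G$ is $1$-bounded, (\ref{eq-chi}) implies $\|\chi\|_1^{2j'}\ge\delta^2/16$. Write $\chi=|\chi|\chi_0$ with $|\chi_0|=1$. Then
\[\|\chi^{\otimes i}-\chi_0^{\otimes i}\|^2=2-2\|\chi\|_1^i\le(i/j')\log(16/\delta^2).\]
For $i=\lceil k\ell/\sigma\rceil$ and large $C$, this is at most $\delta^2/64$. So (\ref{eq-chi}) holds for this $i$ with $\chi_0$ in place of $\chi$ and with $\delta^2/64$ on the right. The inner average is now $1$-bounded, so we may drop the square. Multiply $\chi_0$ by a constant so that $\chi_0(\emptyset)=1$, and define $\theta$ by $e(\theta(v))=\overline{\chi_0(\{v\})}$. The probability that some $x_1,\dots,x_i$ has two or more steps is $O(\sigma^2/k)$, which is negligible. This proves the conclusion with $i\sigma/k\ge\ell$ in place of $\ell$. By the triangle inequality, we may move the surplus from $\zeta$ to $\xi$.
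\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-count}]
Since $\delta\le1/L$ and $\tau\le n$, logarithmic factors can be absorbed into powers of $\delta$. The quantities $\delta_1,\delta_2,\ell/\tau,\eta_1,\eta_2,\sigma/\tau$ below are all at least $\delta^{O(1)}$.

\emph{Step 1: replacing the middle function by a phase.} Let
\[\psi(s,m)=\E[w(m+y)F(t,m+y)F'(t,m-y)\mid s,m],\qquad G_*=\overline\psi/2.\]
By (\ref{eq-condw}), $G_*$ is $1$-bounded. Also $\Lambda(F,F',G_*)=\Em|\psi|^2/2\ge\delta^2/2$.

Split $m=m_0+U+V$ and $y_1=y_0-\tilde U+\tilde V$ into independent parts, where $U,V,\tilde U,\tilde V$ have intensity $\tau/8$. Condition on $s,t,m_0,y_0,y_2$ and on the two unions $U+\tilde U$ and $V+\tilde V$. Then $U$ and $V$ are independent $\frac12$-thinnings of these unions. The weight $w(m+y)$ is fixed, $m+y$ depends only on $U$, and $m-y$ depends only on $V$. Two applications of Cauchy--Schwarz bound the conditional average of $FF'G_*$ by $B^{1/4}$, where
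\[B=\E\,G_*(s,m_0+U+V)\overline{G_*(s,m_0+U'+V)}\,\overline{G_*(s,m_0+U+V')}G_*(s,m_0+U'+V'),\]
and $U',V'$ are further independent thinnings. As $B$ does not depend on $t$ or $y_2$, (\ref{eq-w}) gives $\E B\ge(\delta^2/4)^4$.

Unconditionally, $U\setminus U'$, $U'\setminus U$, $V\setminus V'$ and $V'\setminus V$ are independent of intensity $\tau/16$. They are also independent of the common part $m_1=m_0+(U\cap U')+(V\cap V')$. So $\E B$ is the average, over $s$ and $m_1$, of the expression (\ref{eq-box}) for the function $G_*(s,m_1+\cdot)$. We apply Lemma \ref{lem-inverse} whenever this expression is at least half of its lower bound $(\delta^2/4)^4$. Recalling the definition of $G_*$ and conjugating, we obtain
\begin{equation}\label{eq-step1}
\big|\E\,w(m+y)F(t,m+y)F'(t,m-y)\,c\,e(\theta(m'))\big|\ge\delta_1.
\end{equation}
Here $m'$ is a thinning of $m$ of a fixed intensity $\ell\le\tau/4$. The phase $\theta$ and the number $c$, with $|c|\le1$, are determined by $s$, $m\setminus m'$ and independent randomness.

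\emph{Step 2: the outer functions.} Modulo $1$, we can write $\theta=2\vartheta+\varphi$, with $\vartheta$ odd, $\varphi$ even and $|\varphi|\le1/4$. Let $y'$ be a thinning of $y$ of intensity $\ell$. In (\ref{eq-step1}), condition on everything except $m'$ and $y'$, and also on the shape $\pm v_1,\dots,\pm v_N$ of $m'+y'$. The signs $x_i$ and $x_i'$ with which $v_i$ occurs in $m+y$ and in $m-y$ are then independent and uniform. They agree exactly for the steps of $m'$. Hence
\[e(\theta(m'))=\prod_ie(\vartheta(x_iv_i))\,e(\vartheta(x'_iv_i))\,(\lambda_i+\mu_ix_ix_i'),\qquad\lambda_i=\frac{e(\varphi(v_i))+1}2,\quad\mu_i=\frac{e(\varphi(v_i))-1}2.\]
Note that $|\lambda_i|^2+|\mu_i|^2=1$ and $|\mu_i|\le|\lambda_i|$.

Let $t^\circ$ be as in the $\eta$-splitting, and let $S$ be a thinning of $\{1,\dots,N\}$ with probability $(t-t^\circ)/(2\ell)\le\eta\tau/\ell$. Replace $\mu_i$ by $0$ for all $i\in S$. The kernel $\prod_i(\lambda_i+\mu_ix_ix_i')$ is diagonal in the Walsh basis, so it changes in operator norm by at most
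\[\prod_{i\notin S}|\lambda_i|\cdot\Big(1-\prod_{i\in S}|\lambda_i|^2\Big)^{1/2}.\]
By Fact \ref{fact-thin}(i) and (\ref{eq-means}), the left side of (\ref{eq-step1}) changes by at most $2\sqrt{\eta\tau/\ell}$. This is at most $\delta_1/2$ if $\eta$ is below a suitable power of $\delta$.

Let $\zeta$ consist of the steps of $m+y$ indexed by $S$, and let $\xi$ consist of all other steps of $m+y$. After the replacement, the signs in $\zeta$ occur only in $F(t,\xi+\zeta)e(\vartheta(\zeta))$, and all other factors except $w$ are $1$-bounded. Therefore
\[\E\,w(\xi+\zeta)\big|\E_\pm F(t,\xi+\zeta)e(\vartheta(\zeta))\big|\ge\delta_1/2.\]
The pair $(\xi,\zeta)$ is an $\eta$-splitting of $(t,m+y)$, and $s$ is independent of $(t,\xi,\zeta)$. Given all of these, $m\setminus m'$ is an $((s-\ell)/t^\circ)$-thinning of $\xi$. So $\vartheta$ is conditionally independent of $(t,\zeta)$ given $(t^\circ,\xi)$. It follows that $\|F\|_\eta^*\ge\delta_1/2$. By symmetry, we get the same bound for $F'$.

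\emph{Step 3: the middle function.} The $1$-bounded function
\[D(t,\omega)=\E[F'(t,m-y)G(s,m)\mid t,\ m+y=\omega]\]
satisfies $\Lambda(\overline D,F',G)=\|D\|_{2,w}^2\ge\delta^2/2$. By what we have just proved, $D$ correlates with an outer $\eta_1$-atom $a$. That is, $|\Lambda(a,F',G)|\ge\delta^{O(1)}$. Repeating this in the second argument, we find an outer $\eta_2$-atom $a'$ with $|\Lambda(a,a',G)|\ge\delta_2$.

Put $\sigma=(\delta_2/100)^2\min(\eta_1,\eta_2)\tau$. Let $m=\xi+\zeta$ be the $\eta$-splitting of $(s,m)$. Write $y=y_0+y'$, where now $y'$ has intensity $\sigma-(s-s^\circ)$ and $y_0$ has intensity $t-s^\circ-\sigma$. Then $\zeta\pm y'$ is a $(\sigma/t)$-thinning of $m\pm y$. Applying Lemma \ref{lem-local} to $a$ and to $a'$, we obtain
\begin{equation}\label{eq-step3}
\big|\E\,w(m+y)\,c\,e(\theta(\zeta+y'))\,e(\theta'(\zeta-y'))\,G(s,\xi+\zeta)\big|\ge\delta_2/2.
\end{equation}
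Here the odd phases $\theta,\theta'$ are determined by the data $\mathcal D$, consisting of $t,s^\circ,\xi,y_0$ and independent randomness. The coefficient $c$ is determined by $\mathcal D$ and $|\zeta+y'|$, and $|c|\le1$. The triple $(s-s^\circ,\zeta,y')$ is independent of $\mathcal D$.

Put $\varphi=\theta-\theta'$ and $\Pi(\omega)=\prod_{v\in\omega}\cos2\pi\varphi(v)$. Averaging over the signs in $y'$ turns the two exponentials in (\ref{eq-step3}) into $e(2\theta(\zeta))\,e(-\varphi(\zeta))\,\Pi(y')$. Given $\mathcal D$, $s$ and $|\zeta+y'|$, Fact \ref{fact-thin}(i) shows that
\[\E\big|e(-\varphi(\zeta))\Pi(y')-\Pi(\zeta+y')\big|^2=\E\,\Pi(y')^2(1-\Pi(\zeta)^2)\le2\eta\tau/\sigma.\]
We absorb $\Pi(\zeta+y')$ into $c$. For $\eta\le\delta^K$ with $K$ large, this leaves
\[|\E\,w(m+y)\,c\,Z|\ge\delta_2/4,\qquad\text{where }Z=G(s,\xi+\zeta)e(2\theta(\zeta)).\]

Given $\mathcal D$, the factor $wc$ depends only on $\zeta+y'$, which has the fixed intensity $\sigma$. This configuration has room for $k=\lfloor\sigma/(2\eta\tau)\rfloor$ disjoint independent copies of $\zeta$, each with its own independent copy of $s-s^\circ$. So we may replace $Z$ by the average of $k$ conditionally independent copies. By Hoeffding's inequality, this average is within $\delta_2/100$ of $\E[Z\mid\mathcal D]$, except with probability $4\exp(-\Omega(k\delta_2^2))$. For large $K$, this probability is at most $\delta_2/(100n)$. As $w\le n$, we conclude that
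\[\E\,w(m+y)\big|\E[Z\mid\mathcal D]\big|\ge\delta_2/8.\]
Finally, $|\E[Z\mid\mathcal D]|$ is at most the maximum in the definition of $\|G\|_\eta$, which depends only on $s^\circ$ and $\xi$. By (\ref{eq-condw}), $\|G\|_\eta\ge\delta_2/16$.
\end{proof}

\section{Construction of the models}\label{sec-models}

It remains to prove Proposition \ref{prop-model}. By duality, we must show that $g$ and $h$ cannot correlate too strongly with an atom. An atom is approximately determined by a few odd phases. We construct a shorter walk along which these phases are constant, by planting blocks of steps on which they vanish. Then we appeal to (\ref{eq-extremal}). Since $A$ may be sparse, the planting has to be invisible even to rare events. The next lemma ensures this.

\begin{lemma}\label{lem-ratio}
Let $\mu$ be a probability measure on a finite set. Let $\pi$ be an exchangeable law on $b$-tuples whose $k$-dimensional marginals satisfy $\pi^{(k)}\le4^k\mu^{\otimes k}$ for all $k$. Let $\sigma,\lambda>0$ with $b\lambda\pi^{(1)}\le\sigma\mu$. Let $Q$ be the law of the union of a sample from $\Poi(\sigma\mu-b\lambda\pi^{(1)})$ and the entries of $j$ samples from $\pi$, all independent. Let $R$ be the density of $Q$ with respect to $P=\Poi(\sigma\mu)$. Put $u=1+j+(j-\lambda)^2$. If $p$ is an even positive integer and $b^2up/\sigma$ is below a suitable absolute constant, then
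\[\|R-1\|_{L^p(P)}=O\big(b\sqrt{up/\sigma}\big).\]
\end{lemma}

\begin{proof}
Take a variable $X_v$ for each $v$ in the support of $\mu$, and put $x=\sum_v\mu(v)X_v$. The Charlier polynomials $C_\alpha$ are defined by
\[\mathcal E_X(\omega)=e^{-\sigma x}\prod_{v\in\omega}(1+X_v)=\sum_\alpha C_\alpha(\omega)X^\alpha.\]
For any number of sets of variables $X^{(i)}$, we have
\[\E_P\prod_i\mathcal E_{X^{(i)}}=\exp\Big(\sigma\sum_v\mu(v)\Big(\prod_i(1+X_v^{(i)})-1-\sum_iX^{(i)}_v\Big)\Big).\]
So all mixed moments of the $C_\alpha$ are non-negative. They form an orthogonal basis of $L^2(P)$, with $\|C_\alpha\|_2^2=(\sigma\mu)^\alpha/\alpha!$. The function $R$ has polynomial growth, so it lies in $L^2(P)$.

Put $\ell=b\sum_v\pi^{(1)}(v)X_v$ and $B=\E_\pi\prod_{i\le b}(1+X_{v_i})$. Then
\[\E_P[R\,\mathcal E_X]=e^{-\lambda\ell}B^j=e^{(j-\lambda)\ell}\,(e^{-\ell}B)^j.\]
The coefficients of $e^{-\ell}$ and of $B$ are bounded in modulus by those of $e^{4bx}$, and $e^{-\ell}B$ has no linear term. So the coefficients of the displayed series are bounded in modulus by those of $M(8bx)$, where
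\[M(y)=e^{|j-\lambda|y}(e^y-y)^j=\sum_kM_ky^k.\]
Clearly $M_k\le(2u)^k/k!$. Using $e^y-y\le e^{y^2}$ at $y=\sqrt{k/u}$, we also get $M_k\le(e^2\sqrt{u/k})^k$.

Let $R_k$ be the part of the expansion of $R$ with $|\alpha|=k$, so that $R_0=1$. Each coefficient of $R_k$ has modulus at most $(8b/\sigma)^kk!M_k$. Since mixed moments are non-negative and $p$ is even,
\[\|R_k\|_p\le(8b/\sigma)^kk!M_k\|C_k\|_p,\qquad\text{where }C_k=\sum_{|\alpha|=k}C_\alpha.\]
Here $C_k$ is the coefficient of $y^k$ in $(1+y)^Ne^{-\sigma y}$, and $N$ is Poisson with mean $\sigma$. For complex $|y|=\rho\le1/p$, we have
\[\E\big|(1+y)^Ne^{-\sigma y}\big|^p=\exp\big(\sigma(|1+y|^p-1-p\re y)\big)\le\exp(3\sigma p^2\rho^2).\]
Cauchy's formula gives $\|C_k\|_p\le\rho^{-k}\exp(3\sigma p\rho^2)$.

For $1\le k\le\sigma/p$, take $\rho=\sqrt{k/(\sigma p)}$ and the second bound on $M_k$. This gives $\|R_k\|_p\le(8e^5b\sqrt{up/\sigma})^k$. For larger $k$, take $\rho=1/p$ and the first bound on $M_k$. This gives $\|R_k\|_p\le(16e^3bup/\sigma)^k$. Summing over $k\ge1$ proves the lemma.
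\end{proof}

We can now construct the blocks.

\begin{lemma}\label{lem-blocks}
Let $r\le n^{1/8}$, and let $\theta_1,\dots,\theta_r$ be odd phases with values in $n^{-3}\Z$. Let $\sigma\le n$ and $1\le\sigma'\le(rL)^{-20}\sigma$. Then there are an integer $b=O(rL)$ and a measure $\beta$ on $b$-tuples of steps, called blocks, with the following properties.
\begin{itemize}
\item[(i)] The measure $\beta$ is invariant under negating a whole block. Every $\theta_i$ takes an integer value on every block in its support.
\item[(ii)] The $b$ marginals of $\beta$ sum to at most $\nu$. The blocks whose first entry shares no non-zero coordinate with another entry have mass at least $1/(4b)$.
\item[(iii)] Let $s'\in[\sigma',2\sigma')$ and $P=\Poi((\sigma+s')\nu)$. Let $Q$ be the law of the union of a sample from $\Poi(\sigma\nu)$ and the entries of an independent collection of blocks with law $\Poi(s'\beta)$. Then every function $\varphi$ with values in $[0,1]$ satisfies
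\[\E_P\varphi\le e^{1/L}\E_Q\varphi+n^{-5}\qquad\text{and}\qquad\E_Q\varphi\le e^{1/L}\E_P\varphi+n^{-5}.\]
\end{itemize}
\end{lemma}

\begin{proof}
The phases define an odd map $\Theta$ from steps to the group $\Gamma=(n^{-3}\Z/\Z)^r$. Let $b$ be the least even integer with $2^b\ge|\Gamma|$.

Consider any step law $\nu_*$, and let $P_k$ be the law of the sum of $\Theta$ over $k$ independent samples from it. The Fourier coefficients $\widehat P_1(\chi)$ are real. By H\"older's inequality, for $x\in\Gamma$ and $k\le b$,
\[P_{b-k}(x)\le\E_\chi|\widehat P_1(\chi)|^{b-k}\le P_b(0)^{1-k/b}\le2^kP_b(0),\]
where we used $P_b(0)\ge1/|\Gamma|$. Let $\pi$ be the law of $b$ independent samples conditioned on $\Theta$ summing to zero. Then $\pi$ is exchangeable and invariant under negation, and $\pi^{(k)}\le2^k\nu_*^{\otimes k}$.

The marginal $\pi^{(1)}$ need not equal $\nu_*$, so we iterate. Put $\nu_0=\nu$. Given the step law $\nu_i$, let $\pi_i$ be the corresponding law on blocks, and let $\nu_{i+1}=2\nu_i-\pi_i^{(1)}$. This is again a step law. Let $J\ge1$ be minimal with $2^{-J}\sigma'\le1$, so that $J=O(L)$. We have $2^{-i}\nu_i\le\nu$ for all $i$, and
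\[\nu=\sum_{i<J}2^{-i-1}\pi_i^{(1)}+2^{-J}\nu_J.\]
Define $\beta=b^{-1}\sum_{i<J}2^{-i-1}\pi_i$. Property (i) and the first part of (ii) are immediate. Under $\pi_0$, the first entry meets another entry with probability at most $4b\kappa(\nu)\le4bn^{-1/4}\le1/2$. This gives the second part of (ii).

For (iii), put $\sigma_i=2^{-i}\sigma/(J+1)$, so that $\sum_{i\le J}\sigma_i\nu_i\le\sigma\nu$. Both $P$ and $Q$ are laws of unions of $J+2$ independent parts. One part has the same law $\Poi(\sigma\nu-\sum_i\sigma_i\nu_i)$ in both cases. The other parts are as follows.
\begin{itemize}
\item For $i<J$, put $\lambda_i=2^{-i-1}s'/b$. Under $P$, the $i$-th part has law $\Poi(\sigma_i\nu_i+b\lambda_i\pi_i^{(1)})$. Under $Q$, it is a sample from $\Poi(\sigma_i\nu_i)$ together with $j$ blocks from $\pi_i$, where $j$ is Poisson with mean $\lambda_i$.
\item Put $\lambda_J=2^{-J}s'\le2$. The $J$-th part has law $\Poi((\sigma_J+\lambda_J)\nu_J)$ under $P$, and law $\Poi(\sigma_J\nu_J)$ under $Q$.
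\end{itemize}
For fixed $j$, Lemma \ref{lem-ratio} applies to each of these pairs. For $i<J$, its hypothesis on the marginals holds because $b\lambda_i\le\sigma_i$. For $i=J$, we use tuples of length $1$ and $j=0$.

Outside an event of probability $n^{-10}$, we have $u=O((\lambda_i+1)L^2)$. Also $(\lambda_i+1)/\sigma_i=O(L\sigma'/\sigma)$. Taking $p=2\lceil L\rceil$, we get $\|R-1\|_p=O(L^{-7})$. By Markov's inequality and Cauchy--Schwarz, the event $|R-1|>L^{-3}$ has probability at most $n^{-10}$ under both laws. So, after removing mass $O(n^{-10})$ from each, the two laws of a part agree up to a factor $1+O(L^{-3})$. Taking the product over the parts gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-model}]
The middle functions with $0\le G\le H$ form a weakly compact convex set, and so do the real outer functions with $\|F\|_{q,w}\le H$. The atoms form convex sets. By the minimax theorem, it therefore suffices to prove that
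\begin{align}
\Em\,g\re a&\le H\,\Em(\re a)_++\eta&&\text{for every middle $\eta$-atom $a$,}\label{eq-dualG}\\
\Eo\,wh\re a&\le H\,\|\re a\|_{q',w}+\eta&&\text{for every outer $\eta$-atom $a$,}\label{eq-dualF}
\end{align}
where $q'=q/(q-1)$. We treat the two cases together. Recall that $\eta\ge n^{-o(1)}$.

\emph{Approximating the atom.} Let $(s_1^\circ,\xi_1,\zeta_1)$ be the $\eta^6$-splitting of $(s,\omega)$. Apply Lemma \ref{lem-local} with $\sigma=s-s_1^\circ$. The thinning of $\xi_1$ in that lemma has probability $s^\circ/s_1^\circ$, which is determined by $s_1^\circ$. Replace the expectation defining $\hat a$ by the average of $r=\eta^{-5}$ independent samples. Then round the sampled phases to multiples of $n^{-3}$, keeping them odd. This gives
\[\tilde a=\frac1r\sum_{i=1}^rc_i\,e(\theta_i(\zeta_1)),\qquad|c_i|\le1.\]
The $\theta_i$ are determined by $s_1^\circ$, $\xi_1$ and the sampling. In the middle case, so are the $c_i$. In the outer case, the $c_i$ may also depend on $s$ and $|\zeta_1|$.

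Before rounding, the mean square error is $O(\eta^5)$ for each fixed $(s,\omega)$. Rounding costs $O(n^{-3})$ times the number of steps. Hence $a-\tilde a$ has $L^2$-norm $O(\eta^{5/2})$ with respect to each of the weights $1$, $w$ and $g$. As $H\le\eta^{-1}$, it is enough to prove (\ref{eq-dualG}) and (\ref{eq-dualF}) for $\tilde a$, with error $1/n$ in place of $\eta$.

\emph{Planting.} Let $s_2^\circ$ be the value of $s^\circ$ for the $\eta^{127}$-splitting. Put $\sigma'=\eta^{127}\tau$ and $\sigma=s_2^\circ-s_1^\circ\ge\eta^6\tau/2$. Condition on $s_2^\circ$, $\xi_1$ and the sampling. Then $s'=s-s_2^\circ$ is uniform in $[\sigma',2\sigma')$, and $\zeta_1$ has law $P=\Poi((\sigma+s')\nu)$. Since $rL\le\eta^{-6}$, Lemma \ref{lem-blocks} applies. Write $\E_Q$ for expectation when $\zeta_1$ is instead drawn from $Q$. So $\zeta_1$ is now the union of some $\zeta_0\sim\Poi(\sigma\nu)$ and a collection of blocks.

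Condition also on $\zeta_0$, and denote the resulting expectation by $\E'$. By Lemma \ref{lem-blocks}(i), the numbers $e(\theta_i(\zeta_1))$ are now constant. Thus $\tilde a$ is constant in the middle case. In the outer case, $\tilde a$ is unchanged when any of the blocks is negated.

Let $M$ be the $\beta$-mass of the blocks with non-zero sum, and let $\nu'$ be the law of the sum of such a block. By Lemma \ref{lem-blocks}(ii), we have $M\ge1/(4b)$ and $M^2\kappa(\nu')\le\kappa(\nu)$. So
\[W'=(z+\Sigma\xi_1+\Sigma\zeta_0,\ \nu',\ M\sigma')\]
is a walk, and $M\sigma'\ge\eta^{K'}\tau\ge1$ for a suitable absolute constant $K'$. Let $f^\flat$ be the average of $f$ over all ways of negating whole blocks, and put $H_0=e^{1/L}\eta^{-K'\gamma}$. Then (\ref{eq-extremal}) gives
\begin{equation}\label{eq-flat}
\E'(f^\flat)^q=\Psi(W')\le H_0\Psi.
\end{equation}

We also have
\begin{equation}\label{eq-bar}
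\E'\bar f^{\,q}\le H_0\Psi.
\end{equation}
Indeed, $\bar f$ is the average of $f^\flat$ after all individual steps have been given independent random signs. The re-signed blocks form a Poisson collection for a symmetric measure that still satisfies Lemma \ref{lem-blocks}(ii). So the argument for (\ref{eq-flat}) applies to it, for each choice of signs in $\xi_1+\zeta_0$. Jensen's inequality then gives (\ref{eq-bar}).

\emph{Conclusion.} We have $g=wh=f\bar f^{\,q-1}/\Psi$, and $\bar f$ does not depend on signs. In the middle case, H\"older's inequality with (\ref{eq-flat}) and (\ref{eq-bar}) gives
\[\E'g=\E'f^\flat\bar f^{\,q-1}/\Psi\le H_0.\]
As $\tilde a$ is constant under $\E'$, it follows that
\[\E_Q\,g\,(\re\tilde a)_+\le H_0\,\E_Q(\re\tilde a)_+.\]
In the outer case, H\"older's inequality and (\ref{eq-flat}) give
\[\E_Q\,wh\,|\re\tilde a|=\Psi^{-1}\E_Q\,f^\flat\bar f^{\,q-1}|\re\tilde a|\le H_0^{1/q}\big(\E_Q\,w|\re\tilde a|^{q'}\big)^{1/q'}.\]
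All the integrands are non-negative and at most $n^\gamma$. By Lemma \ref{lem-blocks}(iii), we may return from $Q$ to $P$ on both sides of these two inequalities. This costs a factor of at most $e^{2/L}$ and an additive error below $1/n$. Since $H=e^{2/L}H_0$, we obtain (\ref{eq-dualG}) and (\ref{eq-dualF}).
\end{proof}

\end{document}
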